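\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\Conn}{Conn}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\title{Frobenius Structures on Conformal Blocks in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the flat bundles of conformal blocks of any modular fusion category, in any genus, are defined over a number field and carry Frobenius structures at almost all primes. Consequently they are globally nilpotent, and their horizontal sections along algebraic curves are given by $G$-functions. These properties are predicted by the conjecture that conformal blocks are of geometric origin, which itself remains open.
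\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and overview}
A modular fusion category produces representations of the mapping class groups of all surfaces \cite{Tur,BK}. Through the Riemann--Hilbert correspondence these become flat bundles on moduli spaces of curves, the bundles of \emph{conformal blocks}. Examples are the Knizhnik--Zamolodchikov (KZ) connection at positive integral level, the Hitchin connection, and the connections attached to strongly rational vertex operator algebras \cite{DGT,DW}.

Conformal blocks are expected to be of geometric origin, that is, to occur in Gauss--Manin connections; see Etingof--Varchenko \cite{EV} and Godfard \cite{God}. This expectation has a Hodge-theoretic consequence, the existence of variations of Hodge structure, which Godfard proved. It also has a $p$-adic consequence, the existence of Frobenius structures. In this paper we prove the latter, for every modular fusion category and every genus.

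\subsection{Motivations and main theorem}
A Gauss--Manin connection over a number field has three arithmetic properties which a general connection with regular singularities lacks.
\begin{enumerate}
\item At almost every prime it is isomorphic to a Frobenius pullback of itself.
\item At almost every prime its Taylor series converge on the whole open unit polydisc. Its solutions are therefore $G$-functions \cite{And}.
\item At almost every prime its $p$-curvature is nilpotent \cite{Katz}.
\end{enumerate}
The Bombieri--Dwork conjecture asserts that, conversely, the differential equations of $G$-functions come from geometry. So these properties are the natural arithmetic test of the expectation above.

A modular functor $\V$ assigns a flat bundle $\V_g(\lambda)$ to each genus $g$ and each tuple of labels $\lambda=(\lambda_1,\dots,\lambda_n)$. The bundle lives on a smooth proper stack $\X_{g,n}$, a twisted version of $\overline{\mathcal M}_{g,n}$; see Section \ref{sec:mf}.

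\begin{thm}\label{thm:main}
Let $\V$ be a modular functor, for instance that of a modular fusion category over $\C$. Fix $g$ and $\lambda$, and put $E=\V_g(\lambda)$. There are a number field $K$, integers $N,c\geq1$, and a model of $(\X_{g,n},E)$ over $\mathcal O_K[1/N]$ such that the following hold for every prime $\p\nmid N$ of $K$.
\begin{enumerate}
\item There is a horizontal isomorphism $(\Phi^*)^cE\cong E$ over $K_\p$, where $\Phi^*$ is pullback by the Frobenius at $\p$.
\item The $\p$-adic radius of convergence of $E$ is $1$. Thus $E$ is a convergent $F$-isocrystal.
\item The reduction of $E$ modulo $\p$ has nilpotent $p$-curvature.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:G}
Let $S$ be a smooth connected curve over $\Qb$, let $f:S\to\X_{g,n}$ be a morphism, and let $t$ be a nonconstant rational function on $S$. The differential module over $\Qb(t)$ defined by $f^*E$ satisfies Galochkin's condition. In particular, its power series solutions with algebraic coefficients are $G$-functions.
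\end{cor}

By Damiolini--Woike \cite{DW}, the conformal blocks of a strongly rational vertex operator algebra form a modular functor. Both statements therefore apply to all such algebras, in all genera.

\begin{rem}
We do not prove geometric origin. Corollary \ref{cor:G} reduces it, along every curve, to the Bombieri--Dwork conjecture. The integer $N$ that we obtain depends on $g$ and $\lambda$.
\end{rem}

\subsection{Methods}
Esnault and Groechenig \cite{EG1,EG2} proved that rigid connections on projective varieties are $F$-isocrystals. Their principle, which we use, is that Frobenius permutes a finite set of connections and hence has a power fixing each of them. Their theorem does not apply directly, because a single bundle of conformal blocks has no reason to be rigid. On $\mathcal M_{0,4}$, for instance, an irreducible local system of rank at least three is never rigid if each of its three local monodromies has distinct eigenvalues.

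What is rigid is the collection of \emph{all} conformal blocks together with their gluing isomorphisms. This is Ocneanu rigidity \cite{ENO}. The idea of using it in place of the rigidity of one local system is Godfard's \cite{God}.

The two ideas cannot be combined as they stand. A modular functor consists of infinitely many bundles, and we know of no prime at which all of them have good reduction. We overcome this with a compactness argument: for each bundle, finitely many of the axioms already leave only finitely many possibilities (Proposition \ref{prop:finite}). This finite set of axioms is defined over a number field and has good reduction at almost all primes. Frobenius pullback then acts on its solutions. The argument uses neither Hodge theory nor semisimplicity of the monodromy, and it applies to any rigid system of flat bundles (Theorem \ref{thm:system}).

\subsection{Related work and speculations}
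For Wess--Zumino--Witten models in genus zero, geometric origin is known through hypergeometric integrals; see \cite{SV,Ram,Bel,BFM}. Theorem \ref{thm:main} follows from those constructions in that case. It follows from \cite{EG1} for those conformal blocks which happen to be irreducible and rigid. We know of no earlier result covering all modular categories or all genera.

\begin{rem}
We expect that one integer $N$ works for all $g$ and $\lambda$. We also expect analogous results for the conformal blocks of $C_2$-cofinite vertex operator algebras that are not rational. Ocneanu rigidity is unavailable there, and our proof does not apply.
\end{rem}

\begin{rem}
Esnault and Groechenig \cite{EG3} have recently used Frobenius structures to prove new cases of the Grothendieck--Katz conjecture. It would be interesting to know whether Theorem \ref{thm:main} leads to that conjecture for conformal blocks.
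\end{rem}

\subsection{Organization of the paper}
Section \ref{sec:mf} recalls modular functors and the form of Ocneanu rigidity that we need. Section \ref{sec:statement} sets up Frobenius pullback and states the general theorem on rigid systems. Section \ref{sec:proofs} contains the proofs.

\section{Modular functors}\label{sec:mf}

\subsection{Flat bundles on stacks}
We regard $\Qb$ as a subfield of $\C$. All stacks are Deligne--Mumford. A \emph{flat bundle} on a smooth stack $\X$ over a ring is a vector bundle with an integrable connection relative to that ring. Flat bundles and horizontal maps form a category $\Conn(\X)$.

A connection is a linear splitting of the first jet sequence, so comparison theorems for coherent sheaves extend to flat bundles. We use two of them, both for $\X$ smooth and proper.
\begin{itemize}
\item Over $\C$, the category $\Conn(\X)$ is equivalent to that of finite-dimensional local systems on $\X^{\mathrm{an}}$, by GAGA \cite{Hall}. The fundamental group of each component of $\X^{\mathrm{an}}$ is finitely generated.
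\item Over a complete discrete valuation ring, $\Conn(\X)$ is equivalent to the category of flat bundles on the formal completion $\widehat\X$, by Grothendieck's existence theorem \cite[Theorem 1.4]{Ols}.
\end{itemize}
Both equivalences respect pullbacks, direct sums and tensor products.

\subsection{Definition}
We follow the formulation in \cite{God}; see also \cite{DE}. Fix integers $r,s\geq1$. Let $\overline{\mathcal M}_{g,n}(r)$ be the stack of $r$-twisted stable curves with a section at each marking. Let $\X_{g,n}$ be the stack over it of $s$-th roots of the determinant of the Hodge bundle. These stacks are connected, smooth and proper. They are defined over $\Qb$, as are the gluing, forgetful and permutation maps between them. A local system on $\X_{g,n}$ is a representation of a central extension of the mapping class group of a surface with $n$ boundary circles, in which Dehn twists have finite order.

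Let $\Lambda$ be a finite set with an involution $\mu\mapsto\mu^\dagger$ and a fixed element $0$.

\begin{defn}\label{defn:mf}
A \emph{modular functor} consists of flat bundles $\V_g(\lambda)$ on $(\X_{g,n})_\C$, for $\lambda\in\Lambda^n$, together with horizontal isomorphisms of the following kinds:
\begin{itemize}
\item for the separating and nonseparating gluing maps $\xi$ and $\xi'$,
\[
\xi^*\V_{g_1+g_2}(\lambda,\lambda')\cong\bigoplus_{\mu}\V_{g_1}(\lambda,\mu)\boxtimes\V_{g_2}(\lambda',\mu^\dagger),\qquad
\xi'^*\V_{g+1}(\lambda)\cong\bigoplus_\mu\V_g(\lambda,\mu,\mu^\dagger);
\]
\item an isomorphism of $\V_g(\lambda,0)$ with the pullback of $\V_g(\lambda)$ under the forgetful map;
\item isomorphisms for permutations of the markings, and a trivialization of $\V_0(0,0,0)$.
\end{itemize}
They must satisfy the usual coherence conditions. Each such condition equates two composites of pullbacks, sums and tensor products of these isomorphisms. Finally, $\V_0(\mu,\nu,0)$ must have rank $1$ if $\nu=\mu^\dagger$ and rank $0$ otherwise.
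\end{defn}

We refer to \cite{God} for the list of coherence conditions and for the conventions in the unstable range. Only their general shape matters here.

Every modular fusion category gives a modular functor for suitable $r$ and $s$, whose monodromy representations are those of Reshetikhin and Turaev \cite{Tur,BK,God}.

\subsection{Ocneanu rigidity}
The following known result is our only input from the theory of tensor categories.

\begin{thm}[Ocneanu rigidity; \cite{ENO,God}]\label{thm:ocneanu}
For fixed $r$, $s$ and $\Lambda$, there are at most countably many modular functors up to isomorphism.
\end{thm}

We recall where this comes from. The genus zero part of a modular functor defines a semisimple balanced braided category with finitely many simple objects \cite{BK}. This category has duals by Etingof--Penneys \cite{EP}, so it is a ribbon fusion category. Only finitely many such categories have given fusion rules \cite[\S2.7]{ENO}. Finally, the higher genus data are determined by the genus zero data, up to finitely many choices of normalization \cite{AU,God}.

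\section{Conformal blocks at a prime: Statement}\label{sec:statement}

In this section $p$ is an odd prime and $W$ is the ring of integers of a finite unramified extension of $\mathbb Q_p$, with residue field $\mathbb F_q$. Formal schemes are $p$-adic and smooth over $W$. We impose no nilpotence condition on connections. The material in \S\ref{ssec:frob} and \S\ref{ssec:radius} is standard (compare \cite{BO,DGS,EG2}), and we include proofs in the form that we need.

\subsection{Frobenius pullback}\label{ssec:frob}
Let $f,h:U\to Y$ be morphisms of formal schemes which agree modulo $p$, and let $E\in\Conn(Y)$. In local coordinates $t=(t_1,\dots,t_d)$ on $Y$, put
\begin{equation}\label{eq:taylor}
\epsilon_{f,h}(f^*e)=\sum_{m\in\mathbb N^d}\frac{(f^*t-h^*t)^m}{m!}\;h^*(\nabla_{\partial/\partial t}^{\,m}e).
\end{equation}
The sum converges, because $v_p(p^{|m|}/m!)\geq|m|(p-2)/(p-1)$.

Modulo $p^n$, the ideal $(p)$ has nilpotent divided powers, and \eqref{eq:taylor} is the pullback of the PD stratification defined by $\nabla$ \cite[Theorem 4.8]{BO}. Hence $\epsilon_{f,h}:f^*E\to h^*E$ is a horizontal isomorphism independent of the coordinates. It satisfies the cocycle condition, is natural in $E$, $U$ and $Y$, and respects sums and tensor products.

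The $q$-power Frobenius of $U\otimes\mathbb F_q$ lifts locally to a $W$-morphism $U\to U$. Pulling back by local lifts and gluing by \eqref{eq:taylor} defines a $W$-linear functor $\Phi^*_U:\Conn(U)\to\Conn(U)$. Frobenius commutes with every morphism over $\mathbb F_q$. So for $f:U'\to U$, formula \eqref{eq:taylor} also gives isomorphisms
\begin{equation}\label{eq:natural}
f^*\Phi_U^*\cong\Phi_{U'}^*f^*.
\end{equation}
By the cocycle condition, they are compatible with composition in $f$.

By a \emph{chart} we mean an affine formal scheme $U=\Spf A$ with \'etale coordinates $t_1,\dots,t_d\in A^\times$. Every formal scheme is covered by charts. On a chart we write $\theta_i=t_i\partial/\partial t_i$ and $D_i=\nabla_{\theta_i}$. We use the Frobenius lift $\Phi$ with $\Phi(t_i)=t_i^q$, for which $\theta_i\Phi=q\Phi\theta_i$.

\begin{prop}\label{prop:frob}
For each smooth proper stack $\X$ over $W$ there is a $W$-linear functor $\Phi^*:\Conn(\X)\to\Conn(\X)$ which preserves ranks. These functors commute coherently with direct sums, tensor products, pullbacks along morphisms of stacks, and the isomorphisms induced by $2$-morphisms. Moreover $\Phi^*$ is fully faithful.
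\end{prop}

\begin{proof}
We may replace $\X$ by $\widehat\X$. By \'etale descent, a flat bundle $E$ on $\widehat\X$ is a family of flat bundles $E_x\in\Conn(U)$, compatible with pullback and indexed by all morphisms $x:U\to\widehat\X$ from smooth formal schemes. Set $(\Phi^*E)_x=\Phi_U^*E_x$, with transition maps given by \eqref{eq:natural}. Morphisms and $2$-morphisms of stacks act only on the index $x$, so the compatibilities follow.

For full faithfulness, apply the following claim to the bundle of homomorphisms between two flat bundles: on a chart, $e\mapsto\Phi^*e$ is a bijection from the horizontal sections of $E$ to those of $\Phi^*E$.

The ring $A$ is free over $\Phi(A)$ on the monomials $t^j$ with $0\leq j_i<q$. A section of $\Phi^*E$ is therefore uniquely of the form $\sum_jt^j\Phi^*e_j$, and
\[
D_i\Big(\sum_jt^j\Phi^*e_j\Big)=\sum_jt^j\,\Phi^*(j_ie_j+qD_ie_j).
\]
If $j_i\neq0$, then $q/j_i\in pW$, so $j_i+qD_i$ is injective on $E$. Thus the section is horizontal exactly when $e_j=0$ for $j\neq0$ and $e_0$ is horizontal. This proves the claim. The resulting local preimages are unique, so they glue.
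\end{proof}

\subsection{Radius of convergence and $p$-curvature}\label{ssec:radius}
Let $U=\Spf A$ be a chart, and give $A[1/p]$ the $p$-adic norm with unit ball $A$. Let $E$ be a flat bundle on $U$ with a basis $e$, written as a row vector. In variables $x=(x_1,\dots,x_d)$, put
\[
\tau=\sum_m\binom{\theta}{m}x^m,\qquad T=\sum_m\binom{D}{m}x^m .
\]
Then $\tau:A\to A[[x]]$ is the unique continuous $W$-algebra map which lifts the identity and sends $t_i$ to $t_i(1+x_i)$. The map $T:E\to E[1/p][[x]]$ is $\tau$-semilinear. Write $Te=eG(x)$ with $G=\sum_mG_mx^m$.

\begin{defn}
The \emph{radius of convergence} of $E$ is
\[
R(E)=\sup\{\,0<\rho<1:\ \sup\nolimits_m|G_m|\rho^{|m|}<\infty\,\}.
\]
A flat bundle on a stack \emph{has radius $1$} if $R=1$ on every chart mapping to the stack on which the bundle is free.
\end{defn}

Since $m!\,G_m$ is integral, $R(E)\geq p^{-1/(p-1)}$. A change of basis by $P\in\mathrm{GL}(A[1/p])$ replaces $G$ by $P^{-1}G\,\tau(P)$, and $\tau(P)$ has bounded coefficients. Hence $R(E)$ depends only on $E[1/p]$.

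The first assertion below is Dwork's trick.

\begin{prop}\label{prop:dwork}
Suppose that $(\Phi^*)^cE[1/p]\cong E[1/p]$ for some $c\geq1$. Then $R(E)=1$, and $E/pE$ has nilpotent $p$-curvature.
\end{prop}

\begin{proof}
Write $D_ie=eN_i$. The series $G$ is the unique solution of
\[
(1+x_i)\,\partial G/\partial x_i=G\,\tau(N_i),\qquad G(0)=1.
\]
In the basis $\Phi^*e$, the bundle $\Phi^*E$ has connection matrices $q\Phi(N_i)$. Put $y_i=(1+x_i)^q-1$. For $a\in A$ we have $\tau(\Phi a)(x)=\Phi(\tau a)(y)$. Indeed, both sides are algebra maps which agree on the $t_i$ and modulo $x$, and the coordinates are \'etale. The differential equation now shows that the series attached to $\Phi^*E$ is
\[
\sum_m\Phi(G_m)\,y^m .
\]
The Gauss norm of $y_i$ at radius $\rho<1$ is at most $h(\rho)=\max(\rho^q,\rho/p)$, and $|\Phi(G_m)|\leq|G_m|$. So $h(\rho)<R(E)$ implies $\rho\leq R(\Phi^*E)$.

The function $h$ is continuous and $h(\rho)<\rho$ on $(0,1)$. It follows that $R(\Phi^*E)\geq R(E)$, with strict inequality if $R(E)<1$. The same holds for every iterate of $E$ under $\Phi^*$. Since $R((\Phi^*)^cE)=R(E)$, we conclude that $R(E)=1$.

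Modulo $p$ we have $\theta_i^p=\theta_i$, so the $p$-curvature in the direction $\theta_i$ is $\psi_i=D_i^p-D_i$. The Artin--Schreier identity $\prod_{j=0}^{p-1}(D_i-j)\equiv D_i^p-D_i$ gives
\[
\psi_i^{\,\ell}\equiv(p\ell)!\binom{D_i}{p\ell}\pmod p .
\]
Choose $\rho$ with $p^{-1/p}<\rho<1$. As $R(E)=1$ and $v_p((p\ell)!)\geq\ell$, the right-hand side applied to $e$ has norm $O(p^{-\ell}\rho^{-p\ell})$. This tends to zero. Thus $\psi_i^\ell$ kills the basis of $E/pE$ for large $\ell$. The $\psi_i$ are $A/p$-linear and commute with each other \cite{Katz}, so the $p$-curvature is nilpotent.
\end{proof}

\subsection{Rigid systems of flat bundles}
We now isolate the features of Definition \ref{defn:mf} that the proof uses.

\begin{defn}
A \emph{system} $\Sy$ consists of countably many items of each of the following kinds.
\begin{enumerate}[label=(S\arabic*)]
\item \emph{Bundle symbols} $\alpha$, each with a connected smooth proper stack $\X_\alpha$ over $\Qb$ and a rank $n_\alpha\geq0$.
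\item \emph{Isomorphism symbols}, each with a source and a target. These are two expressions on one smooth proper stack over $\Qb$. An \emph{expression} is built from bundle symbols and the trivial line bundle by pullbacks along morphisms over $\Qb$, finite direct sums and tensor products.
\item \emph{Equations} between composites of isomorphisms of expressions. The permitted factors are the isomorphism symbols, their inverses, scalars in $\Qb^\times$, the canonical isomorphisms, and pullbacks, sums and tensor products of these. The canonical isomorphisms are the constraints of $\oplus$, $\otimes$ and pullback, and the isomorphisms induced by $2$-morphisms over $\Qb$.
\end{enumerate}
A \emph{complex solution} assigns to each $\alpha$ a flat bundle $E_\alpha$ of rank $n_\alpha$ on $(\X_\alpha)_\C$, and to each isomorphism symbol a horizontal isomorphism, so that all the equations hold. We call $\Sy$ \emph{rigid} if, for each $\alpha$, at most countably many isomorphism classes of $E_\alpha$ occur in complex solutions.
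\end{defn}

A \emph{finite part} of $\Sy$ is a finite set of items containing every symbol mentioned by any of its members. It is again a system. Its stacks, morphisms and scalars are defined over some $\mathcal O_K[1/N]$, so we can speak of its solutions over any algebra over that ring.

\begin{thm}\label{thm:system}
Let $(E_\alpha)$ be a complex solution of a rigid system, and fix $\alpha$. Then $(\X_\alpha,E_\alpha)$ has a model over some $\mathcal O_K[1/N]$ for which conclusions (1)--(3) of Theorem \ref{thm:main} hold at every prime $\p\nmid N$.
\end{thm}

\section{Conformal blocks at a prime: Proofs}\label{sec:proofs}

Throughout \S\ref{ssec:finite}--\S\ref{ssec:period} we fix a rigid system $\Sy$ and a bundle symbol $\alpha$.

\subsection{Reduction to a finite part}\label{ssec:finite}

\begin{prop}\label{prop:finite}
There is a finite part $\Sy_0$ containing $\alpha$ whose complex solutions realize only finitely many isomorphism classes of $E_\alpha$.
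\end{prop}

\begin{proof}
We first express solutions in coordinates. Choose a base point on each connected component of each stack occurring in $\Sy$, and a finite set of generators of the fundamental group there. For each morphism occurring in $\Sy$, choose paths from the images of base points to base points.

By the Riemann--Hilbert correspondence, a flat bundle $E_\beta$ with a basis at the base point is a tuple of invertible matrices satisfying the relations of $\pi_1(\X_\beta^{\mathrm{an}})$. The monodromy matrices of an expression are polynomials in the entries of these matrices and their inverses. An isomorphism symbol is an invertible matrix at each base point, which intertwines the monodromy of its source and target. An equation between horizontal maps can be checked at the base points. There it is a polynomial identity, since a $2$-morphism acts by the monodromy along a path.

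Solutions of $\Sy$ are therefore described by a countable set $\Sigma$ of polynomial conditions in countably many complex variables. Any finite subset of $\Sigma$ is satisfied by every solution of a large enough finite part.

By rigidity, we can list representations $\varrho_1,\varrho_2,\dots$ of $\pi_1(\X_\alpha^{\mathrm{an}})$ representing all classes of $E_\alpha$ that occur in solutions of $\Sy$. Let $\varphi_j$ be the condition that the matrices of $E_\alpha$ are not simultaneously conjugate to those of $\varrho_j$. It is a first-order condition in the language of fields, with finitely many parameters.

Suppose the proposition is false. Then every finite part containing $\alpha$ has a solution which avoids any prescribed finite set of classes. Hence every finite subset of $\Sigma\cup\{\varphi_1,\varphi_2,\dots\}$ can be satisfied in $\C$. An uncountable algebraically closed field is $\aleph_1$-saturated. This means that a countable set of first-order conditions, in countably many variables and with countably many parameters, can be satisfied as soon as each finite subset can. We obtain a solution of $\Sy$ in which $E_\alpha$ is isomorphic to no $\varrho_j$. This is a contradiction.
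\end{proof}

Fix such a finite part $\Sy_0$, and let $M$ be the number of classes of $E_\alpha$ that it allows.

\subsection{Descent to a number field}

\begin{lem}\label{lem:descent}
For each complex solution $\mathbf E$ of $\Sy_0$ there is a solution $\mathbf E'$ of $\Sy_0$ over $\Qb$ with $E'_\alpha\otimes\C\cong E_\alpha$.
\end{lem}

\begin{proof}
The solution $\mathbf E$ is defined over a finitely generated $\Qb$-subalgebra $B\subset\C$. Let $L$ be its fraction field. Choose $\sigma_0,\dots,\sigma_M\in\mathrm{Aut}(\C/\Qb)$ such that the fields $\sigma_jL$ are algebraically independent over $\Qb$.

Each conjugate $\sigma_j\mathbf E$ is a solution of $\Sy_0$, so two of them have isomorphic $\alpha$-members. Conjugating back, we find $\sigma\in\mathrm{Aut}(\C/\Qb)$ such that $L\otimes_{\Qb}\sigma B\to\C$ is injective and $E_\alpha\cong\sigma E_\alpha$.

This isomorphism and its inverse are defined over a finitely generated $L$-subalgebra $B'\subset\C$ containing $L\otimes\sigma B$. By Chevalley's theorem, the image of $\Spec B'$ in $\Spec(L\otimes\sigma B)$ contains a dense open set. The $\Qb$-points of $\Spec\sigma B$ are dense in $\Spec(L\otimes\sigma B)$. So there is an $L$-algebra map $B'\to\C$ which sends $\sigma B$ into $\Qb$.

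Let $\mathbf E'$ be the specialization of $\sigma\mathbf E$ along $\sigma B\to\Qb$. Specializing the isomorphism along $B'\to\C$ leaves $E_\alpha$ unchanged and gives $E_\alpha\cong E'_\alpha\otimes\C$.
\end{proof}

\subsection{Periodicity of Frobenius}\label{ssec:period}

\begin{proof}[Proof of Theorem \ref{thm:system}]
Restrict the given solution to $\Sy_0$. By Lemma \ref{lem:descent}, we may replace it by a solution $\mathbf E$ over a number field $K\subset\C$ without changing $E=E_\alpha$ over $\C$.

Only finitely many data are involved, so we can spread them out. For a suitable $N$, all stacks of $\Sy_0$ have smooth proper models over $\mathcal O_K[1/N]$. All morphisms, $2$-morphisms and scalars extend to these models, and $\mathbf E$ extends to a solution over $\mathcal O_K[1/N]$. We also take $N$ divisible by $2$ and by the discriminant of $K$.

Let $\p\nmid N$, and let $W$ be the ring of integers of $K_\p$. By Proposition \ref{prop:frob}, the functor $\Phi^*$ preserves ranks and commutes with every operation used to form expressions and equations. So it carries solutions of $\Sy_0$ over $W$ to solutions of $\Sy_0$ over $W$.

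Choose an embedding $K_\p\to\C$ over $K$. The solutions
\[
\mathbf E,\quad\Phi^*\mathbf E,\quad\dots,\quad(\Phi^*)^M\mathbf E
\]
give $M+1$ complex solutions of $\Sy_0$. Hence $(\Phi^*)^aE$ and $(\Phi^*)^bE$ become isomorphic over $\C$ for some $0\leq a<b\leq M$.

They are already isomorphic over $K_\p$. Indeed, the horizontal maps between them form a finite-dimensional $K_\p$-vector space whose formation commutes with field extension. Since $\X_\alpha$ is geometrically connected, a horizontal map is invertible as soon as it is invertible at one geometric point. So the isomorphisms form a nonempty Zariski open subset of that vector space. This subset has a $K_\p$-point because $K_\p$ is infinite.

Clearing denominators, we obtain horizontal maps over $W$
\[
u:(\Phi^*)^aE\to(\Phi^*)^a(\Phi^*)^{b-a}E,\qquad v:(\Phi^*)^a(\Phi^*)^{b-a}E\to(\Phi^*)^aE,
\]
whose two composites are a power of $p$. As $\Phi^*$ is fully faithful and $W$-linear, they come from maps between $E$ and $(\Phi^*)^{b-a}E$ with the same property. Thus $E\cong(\Phi^*)^{b-a}E$ over $K_\p$. Since $1\leq b-a\leq M$, conclusion (1) holds with $c=M!$, independently of $\p$.

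By construction, $\Phi^*$ commutes with pullback to any chart mapping to $\widehat\X_\alpha$. Conclusions (2) and (3) now follow from Proposition \ref{prop:dwork}.
\end{proof}

\subsection{Conformal blocks and $G$-functions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Sy$ be the following system. It has one bundle symbol for each pair $(g,\lambda)$, with stack $\X_{g,n}$ and with rank that of $\V_g(\lambda)$. Its isomorphism symbols and equations are the isomorphisms and coherence conditions of Definition \ref{defn:mf}.

The complex solutions of $\Sy$ are the modular functors with the same $r$, $s$, $\Lambda$ and ranks as $\V$. By Theorem \ref{thm:ocneanu}, the system $\Sy$ is rigid. Theorem \ref{thm:system} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:G}]
Shrink $S$ so that $t$ is a finite \'etale map from $S$ onto an open subset $S'\subset\mathbb G_m$. Shrinking further, assume that $f^*E$ has a basis $(e_l)$ and that $\mathcal O(S)$ has a basis $(b_k)$ over $\mathcal O(S')$. After enlarging $K$ and $N$, all of this is defined over $\mathcal O_K[1/N]$. The differential module in question is $\mathcal N=t_*f^*E$, with basis $(b_ke_l)$.

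For $\p\nmid N$, the formal completion of $S$ is a chart with coordinate $t$. Theorem \ref{thm:main} gives $R(f^*E)=1$ there. We have $T(b_ke_l)=\tau(b_k)\,Te_l$, and $\tau(b_k)$ has integral coefficients. So $\mathcal N$ also has radius $1$. On $S'$ the $p$-adic norm is the Gauss norm, and $|t|=1$. This radius is therefore the usual generic radius $R_\p(\mathcal N)$.

At each of the finitely many remaining primes the generic radius is positive, as it is for any differential module over $K(t)$. Hence the global inverse radius, the weighted sum of the numbers $\log(1/R_\p(\mathcal N))$ over all finite primes, is finite.

The Bombieri--Andr\'e theorem states that a differential module over $K(t)$ has finite global inverse radius if and only if it satisfies Galochkin's condition \cite[Chapter VII]{DGS}. The power series solutions with algebraic coefficients of such a module are $G$-functions \cite[Chapters IV and V]{And}.
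\end{proof}

\end{document}
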